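\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Hfr}{\mathfrak{H}}
\newcommand{\Ms}{\mathsf{M}}
\newcommand{\dom}{\operatorname{dom}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title[Global Regularity for Half-Wave Maps]{Global Regularity and Sharp Growth of Sobolev Norms for the Half-Wave Maps Equation}
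\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the one-dimensional half-wave maps equation
\[
\pt_t\mathbf u=\mathbf u\times|D|\mathbf u
\]
never blow up, on the line or on the torus. More precisely, for $s>\frac12$ the equation is globally well-posed in $H^s$ if and only if $s\ge1$. On the line, the $H^s$-norm of every solution is at most $\exp(o(|t|^{1/2}))$, and any improvement of this rate fails for generic smooth data. The results hold for data of any size and for all complex Grassmannian targets. They rest on a pointwise bound for the energy density, which we derive from the explicit flow formula of G\'erard and Lenzmann by a maximum principle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

We study the Cauchy problem for the half-wave maps equation
\be\tag{HWM}
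\pt_t\mathbf u=\mathbf u\times|D|\mathbf u,\qquad \mathbf u:\R\times\R\to\mathbb S^2,
\ee
where $|D|$ is the Fourier multiplier with symbol $|\xi|$. This quasilinear system is a continuum limit of Calogero--Moser spin chains \cite{ZhSt-15,LeSc-18}. Its conserved energy $\frac12\|\mathbf u\|_{\dot H^{1/2}}^2$ is invariant under scaling. Following \cite{GeLe-24}, we regard (HWM) as the case $(k,d)=(1,2)$ of
\be\label{eq:HWM}\tag{HWM$_d$}
\pt_tU=-\frac i2\,[U,|D|U]
\ee
for maps into the complex Grassmannian
\[
\Gr=\Gr_k(\C^d)=\{U\in\C^{d\times d}: U^*=U,\ U^2=1,\ \operatorname{Tr}U=d-2k\},\qquad 1\le k\le d-1 .
\]
The two equations are linked by $U=\mathbf u\cdot\boldsymbol\sigma$, with the Pauli matrices $\boldsymbol\sigma$. We write $H^s_\bullet$ for the complete metric space of maps $U=U_\infty+V:\R\to\Gr$ with $U_\infty$ constant and $V\in H^s$, and we put $H^\infty_\bullet=\bigcap_sH^s_\bullet$.

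G\'erard and Lenzmann found a Lax pair for (HWM) in \cite{GeLe-18}. In \cite{GeLe-24} they proved local well-posedness of \eqref{eq:HWM} in $H^s_\bullet$ for $s>\frac32$, derived an explicit flow formula, and deduced that all \emph{rational} data have global smooth solutions. Global weak solutions had been constructed by Liu \cite{Li-23}. More recently, G\'erard and Lenzmann extended the rational flow to a continuous flow $\Phi_t$ on the energy space, first on the torus \cite{GeLe-26a} and then on the line \cite{GeLe-26b}, where they also proved soliton resolution in $H^{1/2}_\bullet$. Well-posedness in $H^{1/2}_\bullet$ was also obtained by Tang and Tian \cite{TaTi-26}. They showed in addition that it fails for $s<\frac12$, and they constructed certain non-rational global smooth solutions by iterated perturbation of rational data.

These results leave open whether a general smooth solution stays smooth, because the known conservation laws control no Sobolev norm above $H^{1/2}$. Global well-posedness in $H^s$ for $s>\frac12$, and the behavior of these norms for non-rational data, are raised as open problems on the torus in \cite[Section 2]{GeLe-26a}. See \cite[Section 1.2]{GeLe-26b} for the same obstruction on the line. In this paper we decide the well-posedness question for every $s>\frac12$ in both settings, and we find the optimal growth rate on the line.

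\subsection*{Global Well-Posedness and Its Sharp Range}

Our first result removes the rationality assumption from the global existence theorem of \cite{GeLe-24}. It also goes below the range $s>\frac32$ of the known local theory.

\begin{thm}[GWP for $s\ge1$]\label{thm:gwp}
Let $s\ge1$. For every $U_0\in H^s_\bullet$, equation \eqref{eq:HWM} has a unique solution $U\in C(\R;H^s_\bullet)$ with $U(0)=U_0$. It depends continuously on $U_0$, locally uniformly in time, and
\be\label{eq:main}
\|U(t)\|_{\dot H^s}\le C\exp\big(C|t|^{1/2}\|\pt_xU_0\|_{L^2}\big)\|U_0\|_{\dot H^s}\qquad\text{for all }t\in\R,
\ee
with $C=C(s,d)$. Moreover,
\be\label{eq:littleo}
\log\big(2+\|U(t)\|_{\dot H^s}\big)=o(|t|^{1/2})\qquad\text{as }|t|\to\infty .
\ee
\end{thm}

In particular, all data in $H^\infty_\bullet$ have global smooth solutions. The condition $s\ge1$ cannot be relaxed to any $s>\frac12$, although the equation is well-posed for $s=\frac12$.

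\begin{thm}[Ill-Posedness for $\frac12<s<1$]\label{thm:ill}\
\begin{itemize}
\item[(i)] For every $t>0$ there are data $U_{0,n}\in H^\infty_\bullet$ which converge to a constant in $H^s_\bullet$ for all $s<1$, while $\|U_n(t)\|_{\dot H^r}\to\infty$ for all $r>\frac12$.
\item[(ii)] There is $U_0\in\bigcap_{s<1}H^s_\bullet$ such that $\Phi_t(U_0)\notin H^r_\bullet$ for all $r>\frac12$ and all rational numbers $t>0$. This datum has no solution in $C([0,t_0];H^r_\bullet)$ for any $t_0>0$ and $r>\frac12$.
\end{itemize}
\end{thm}

Together with \cite{GeLe-26b,TaTi-26}, this shows that \eqref{eq:HWM} is well-posed in $H^s_\bullet$ exactly for $s\in\{\frac12\}\cup[1,\infty)$.

\subsection*{Weak Turbulence}

By \cite{GeLe-24}, rational solutions whose Lax operator has simple discrete spectrum are bounded in every $\dot H^s$. Generic smooth solutions behave in the opposite way, and they show that \eqref{eq:littleo} is optimal.

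\begin{thm}[Optimal Growth]\label{thm:turb}
Let $\omega:[1,\infty)\to[1,\infty)$ satisfy $\omega(t)=o(t^{1/2})$. Then, for all $U_0$ in a dense $G_\delta$ subset of $H^\infty_\bullet$,
\[
\limsup_{t\to+\infty}\frac{\log\|U(t)\|_{\dot H^r}}{\omega(t)}=+\infty\qquad\text{for every }r>\tfrac12 .
\]
Furthermore, for each $s\ge1$ there are $c>0$ and data $U_0\in H^\infty_\bullet$ with $\|\pt_xU_0\|_{L^2}$ arbitrarily large such that $\|U(1)\|_{\dot H^s}\ge\exp(c\|\pt_xU_0\|_{L^2})\|U_0\|_{\dot H^s}$.
\end{thm}

\subsection*{Non-Decaying and Periodic Data}

Global regularity requires neither decay nor finite energy. Let $C_b^\infty$ denote the smooth maps all of whose derivatives are bounded, and let $\T=\R/2\pi\mathbb Z$.

\begin{thm}[Global Regularity without Decay]\label{thm:torus}\
\begin{itemize}
\item[(i)] Every $U_0\in C_b^\infty(\R;\Gr)$ has a unique global solution which belongs to $C_b^\infty([-t_0,t_0]\times\R)$ for all $t_0>0$. In particular, smooth data on $\T$ have global smooth solutions.
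\item[(ii)] For $s\ge1$, the flow of \cite{GeLe-26a} restricts to a continuous flow on $H^s(\T;\Gr)$, and
$\|U(t)\|_{\dot H^s(\T)}\le\exp\big(C(1+|t|)\|U_0\|_{H^1(\T)}\big)\|U_0\|_{\dot H^s(\T)}$ with $C=C(s,d)$.
\item[(iii)] Theorem \ref{thm:ill}\,(i) also holds on $\T$. Moreover, there is a smooth solution on $\T$ with $\limsup_{t\to+\infty}t^{-n}\|U(t)\|_{H^r(\T)}=\infty$ for all $n$ and all $r>\frac12$.
\end{itemize}
\end{thm}

\begin{remarks*}
1) Uniqueness in Theorem \ref{thm:gwp} is unconditional. We prove it in $C(I;H^s_\bullet)$ for all $s>\frac12$.

2) We do not know the optimal growth rate on $\T$.

3) The energy space theory is used only for Theorems \ref{thm:ill}\,(ii) and \ref{thm:torus}\,(ii), in the following form. The flow of smooth rational solutions extends to a continuous map $\Phi:\R\times\mathcal X\to\mathcal X$ for $\mathcal X=H^{1/2}_\bullet$ \cite[Theorem 1.3]{GeLe-26b} and for $\mathcal X=H^{1/2}(\T;\Gr)$ \cite[Theorem 2.1]{GeLe-26a}. In the first case, the explicit formula \eqref{eq:explicit} below remains valid.
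\end{remarks*}

\subsection*{Strategy of Proofs}

We prove estimates for rational solutions which do not depend on their degree. The explicit formula of \cite{GeLe-24}, modeled on G\'erard's formula for the Benjamin--Ono equation \cite{Ge-23}, determines the solution at a point $(t,z)$ through a Wiener--Hopf problem with the Hermitian symbol $x-z+tU_0(x)$. Since $U_0^2=1$, this symbol degenerates only at the two points $x=z\pm t$. Outside the interval between them it is definite, and there the solution of the Wiener--Hopf problem obeys a universal bound. In Section \ref{sec:density} we carry this bound into the interval. As in the Bernstein--Walsh lemma, we multiply by a bounded holomorphic function and apply a maximum principle. Here the zeros of the multiplier are placed according to the local oscillation of $U_0$. The outcome is a pointwise bound for the energy density.

In Section \ref{sec:sobolev} we show that the energy density controls all Sobolev norms. The tools are a reduction of Birman--Schwinger type and norm-controlled inversion in the sense of \cite{GrKl-13}. In Sections \ref{sec:gwp} and \ref{sec:torus} we pass to general data by equicontinuity, in the spirit of \cite{KiVi-19}.

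All lower bounds come from one construction, given in Section \ref{sec:lower}. A modulated wave $u_1+iu_2$ of high positive frequency moves with local velocity $-u_3$, and so it focuses when $u_3$ is linear. Generic growth then follows from a Baire argument of the kind used in \cite{Ha-14,GeGr-17}.

\section{Preliminaries and Notation}

We use the Frobenius norm for matrices and put $\widehat f(\xi)=\int f(x)e^{-ix\xi}dx$. Constants $C,c>0$ may depend on $d$. Let $\Pi_\pm$ be the projections of $L^2(\R;\C^d)$ onto the Hardy spaces $L^2_\pm$. Operators act on matrix-valued functions column by column, and $\|\cdot\|$ is the $L^2$-norm or the operator norm. For $U=U_\infty+V$ we set $V_\pm=\Pi_\pm V$, so that $V_-=V_+^*$. The Toeplitz and Hankel operators on $L^2_+$ are
\[
T_Uf=\Pi_+(Uf),\qquad H_Uf=\Pi_-(Uf).
\]
The operator $X^*$ acts on $L^2_+$ as $i\pt_\xi$ on the Fourier side, with domain given by $\widehat f\in H^1(0,\infty)$. On this domain we put $I_+f=\widehat f(0^+)$ and $J=\frac i{2\pi}I_+$. Then $xf=X^*f+Jf$. For $z\in\C_+$, the resolvent $R(z)=(X^*-z)^{-1}$ satisfies
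\[
R(z)f=\Pi_+\frac f{x-z}=\frac{f(x)-f(z)}{x-z},\qquad JR(z)f=-f(z).
\]
For rational $f$, the difference quotient also defines $R(z)f$ when $z$ is real.

\subsection*{The Rational Flow}
The following facts are taken from \cite{GeLe-24}. See Theorem 1.5, Lemma 3.2, Section 4, the proof of Lemma 5.2, and Lemma 6.1 there.

\begin{prop}[G\'erard--Lenzmann]\label{prop:GL}
Let $U_0=U_\infty+V:\R\to\Gr$ be rational, $T=T_{U_0}$ and $H=H_{U_0}$.
\begin{itemize}
\item[(i)] The operator $T$ preserves $\dom X^*$, and $T^2=1-H^*H$, $[X^*,T]=V_+J$.
\item[(ii)] The range $\Hfr$ of $H^*$ is a finite-dimensional space of rational functions. It contains the columns of $V_+$ and is invariant under $T$ and $X^*$. The operator $X^*+tT-z$ is invertible on $\Hfr$ for $t\in\R$ and $\Im z\ge0$.
\item[(iii)] There is a global solution $U(t)=U_\infty+V(t)$ in $C(\R;H^\infty_\bullet)$, rational for all $t$. There are unitary operators $\UU=\UU(t)$ on $L^2_+$ such that
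\be\label{eq:lax}
\UU^*T_{U(t)}\,\UU=T,\qquad \UU^*X^*\UU=X^*+tT,\qquad J\UU=J,\qquad \UU V_+=V_+(t).
\ee
\end{itemize}
\end{prop}

In particular, $\|V(t)\|$ is conserved, and we have the explicit formula
\be\label{eq:explicit}
V_+(t,z)=-J(X^*+tT-z)^{-1}V_+\qquad\text{for }z\in\C_+ .
\ee
Since $H_{U(t)}^*H_{U(t)}=\UU H^*H\UU^*$, there is a partial isometry $S=S(t)$ on $L^2_-$ with
\be\label{eq:S}
H\UU^*=SH_{U(t)},\qquad H_{U(t)}=S^*H\UU^* .
\ee
We shall use the invariance of \eqref{eq:HWM} under translations, under $U\mapsto U(\lambda t,\lambda x)$ for $\lambda>0$, and under $U\mapsto-U(-t,x)$, which exchanges $k$ and $d-k$.

\subsection*{The Energy Density}
For rational $U$ and $z\in\R$ we define
\[
Q_z=R(z)V_+=\Pi_+\frac{U(x)-U(z)}{x-z},\qquad e_U(z)=\|Q_z\|^2=\frac12\int_\R\frac{|U(x)-U(z)|^2}{|x-z|^2}\,dx .
\]
We also introduce the scale-invariant quantity
\[
\Lambda_t(U)=|t|^{1/2}\sup_{|I|=|t|}\|U'\|_{L^2(I)}\le|t|^{1/2}\|U'\|,
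\]
where $I$ runs over intervals. Hardy's inequality on $|x-z|<|t|$ and the boundedness of $U$ give
\be\label{eq:hardy}
|t|\,\|e_U\|_\infty\le C(1+\Lambda_t(U))^2 .
\ee

\begin{lem}\label{lem:hankel}
Let $U$ be rational and $H=H_U$. There are linear maps $\mathcal L_1,\mathcal L_2$ from $L^2_+(\R;\C^{d\times d})$ into the Hilbert--Schmidt operators, independent of $z\in\R$, such that
\[
JR(z)H^*=\mathcal L_1(Q_z),\qquad HR(z)H^*=\mathcal L_2(Q_z).
\]
Moreover, $2\pi\mathcal L_1$ is an isometry and $\|\mathcal L_2\|\le\frac1{2\pi}\|e_U\|_\infty^{1/2}$.
\end{lem}

\begin{proof}
For $h\in L^2_-$ we have $H^*h=\Pi_+(V_+h)$. If $z\in\C_+$, then $h/(x-z)$ belongs to $L^2_-$ and has integral zero. Hence
\[
(H^*h)(z)=\frac1{2\pi i}\int Q_zh\,dx,\qquad R(z)H^*h=\Pi_+(Q_zh).
\]
By continuity, both formulas hold for real $z$. The first one defines $\mathcal L_1$, and $2\pi\mathcal L_1$ is an isometry because the columns of $Q^*$ lie in $L^2_-$. For bounded $Q$, let $\mathcal L_2(Q)h=H\Pi_+(Qh)$. The adjoint of this operator is $\Pi_-Q^*H^*$, and $Q^*H^*$ has the integral kernel $\frac1{2\pi i}Q(x)^*Q_x(y)$. Thus $\|\mathcal L_2(Q)\|_{HS}^2\le\frac1{4\pi^2}\int|Q|^2e_U\,dx$.
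\end{proof}

\section{A Priori Bound for the Energy Density}\label{sec:density}

\begin{thm}[Pointwise Bound]\label{thm:density}
Let $U(t)$ be a rational solution.
\begin{itemize}
\item[(i)] For $t\ne0$ we have $|t|\,\|e_{U(t)}\|_\infty\le C\exp(C\Lambda_t(U_0))$.
\item[(ii)] Let $Z\in C_c^\infty(\R;\C^{d\times d})$ and $\|U_0'-Z'\|\le\eps\le1$. For $|t|\ge1$ we have
\[
|t|\,\|e_{U(t)}\|_\infty\le\exp\big(C\eps|t|^{1/2}+C_Z|t|^{2/5}\big),
\]
where $C$ depends only on $d$, and $C_Z$ only on $d$ and $Z$.
\end{itemize}
\end{thm}

By the symmetries, it suffices to estimate the density at time $1$ and position $0$. In the next two lemmas, $U$ denotes the initial datum after this reduction, and $U_1$ the solution at time $1$. We put $\Lambda=\Lambda_1(U)$ and $\kappa(x)=|1-x^2|^{1/2}$.

\subsection*{A Wiener--Hopf Identity}
For a unit vector $c\in\C^d$, define the rational functions
\[
g=(X^*+T)^{-1}V_+c\in\Hfr,\qquad f=c-g,\qquad h=(x+U)f,\qquad q=\langle Uf,h\rangle .
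\]
The brackets denote the pointwise inner product in $\C^d$, linear in the first entry. By \eqref{eq:lax}, we have $\UU(1)g=R(0)V_+(1)c$. Therefore $e_{U_1}(0)$ is the sum of $\|g\|^2$ over an orthonormal basis of vectors $c$, and $Jg=-V_+(1,0)c$.

\begin{lem}\label{lem:WH}
The function $h$ is $O(|x|)$ at infinity and has no poles in $\overline{\C}_-$. The function $q$ is real, $q(\pm1)\le2$, and
\be\label{eq:q}
\kappa|f||h|\le q\quad\text{for }|x|\le1,\qquad \kappa|f||h|\le2x^2\ \text{ and }\ |q|\le4|x|\quad\text{for }|x|\ge1 .
\ee
Moreover,
\be\label{eq:g}
\|g\|^2\le C(1+\Lambda)^2\big(1+\max_{[-1,1]}q\big).
\ee
\end{lem}

\begin{proof}
\textbf{Step 1.} The definition of $g$ says that $(x+U)g=V_+c+Jg+Hg$. Hence
\[
h=xc+U_\infty c-Jg+(V_-c-Hg),
\]
and the last bracket lies in $L^2_-$. So the rational function $\langle h,f\rangle$ has no poles in $\overline\C_-$. It is real on $\R$ because $U=U^*$, and thus it is a polynomial. Expanding $f=c-Jg/x+O(x^{-2})$ at infinity, we find
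\be\label{eq:WH}
\boxed{\langle(x+U)f,f\rangle=x+\beta}\qquad\text{with}\quad\beta=\langle U_1(0)c,c\rangle\in[-1,1].
\ee
Since $Uf=h-xf$ and $|Uf|=|f|$, this yields $q=|h|^2-x(x+\beta)$ and
\[
|h|^2+(x^2-1)|f|^2=2x(x+\beta),\qquad |h|^2+(1-x^2)|f|^2=2q .
\]
For $|x|\le1$, the second identity gives $\kappa|f||h|\le q$ and $|h|^2\le2q$. For $|x|\ge1$, the first gives $|h|\le2|x|$ and $\kappa|f||h|\le2x^2$, and the two together give $|q|\le2x^2$. For $|x|\ge2$ we also have $|q|\le|f||h|\le4|x|$. This proves \eqref{eq:q}.

\step{Step 2.} We have $f=\sum_\pm\frac{(1\pm U)h}{2(x\pm1)}$, and $(1\pm U)h=(x\pm1)(1\pm U)f$ vanishes at $x=\mp1$. Hence $(1\pm U(\mp1))h(x)/(x\pm1)$ is bounded and has no poles in $\overline\C_-$. It follows that
\[
-R(2i)g=\Pi_+\frac f{x-2i}=\Pi_+\sum_\pm\pm\frac{U(x)-U(\mp1)}{2(x\pm1)}\,\frac{h(x)}{x-2i}.
\]
By \eqref{eq:hardy} and the bounds for $h$ in Step 1, $\|R(2i)g\|^2$ is at most the right side of \eqref{eq:g}. Finally, $g=R(2i)(V_+c-Tg-2ig)$. Here $\|R(2i)T\|\le\frac12$, and $R(2i)V_+c=\Pi_+\frac{Uc}{x-2i}$ has norm at most $C$. Thus $\|g\|\le C+4\|R(2i)g\|$.
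\end{proof}

\subsection*{A Maximum Principle}
It remains to bound $q$ on $(-1,1)$. The function $\sigma(x)=\operatorname{artanh}x$ maps $\Omega=\C\setminus\{x\in\R:|x|\ge1\}$ conformally onto the strip $|\Im\sigma|<\frac\pi2$. On $(-1,1)$ we have $d\sigma=dx/\kappa^2$ and $\kappa=1/\cosh\sigma$. Let
\[
\gamma(\tau)=\log(1+2\pi^2/\tau^2),
\]
and note that $\gamma\in L^p(\R)$ for $1\le p<\infty$.

\begin{lem}\label{lem:max}
There is an absolute constant $\eta\in(0,\frac12)$ with the following property. Let $\Lambda'\ge1$, and let $\lambda\ge\kappa^{-2}$ be locally integrable on $(-1,1)$. Suppose that for every compact interval $I\subset(-1,1)$ with $\int_I\lambda=\eta$, and every $x_0\in I$, there is a bounded rational matrix function $P$ without poles in $\overline\C_+$ such that $E=U-P$ satisfies
\be\label{eq:E}
|E(y)|\le\begin{cases}4\eta\,\kappa(x_0)\,u^{1/3}(1+u)^{7/6}&\text{for }|y|<1,\\ \Lambda'|y-x_0|^{1/2}&\text{for }|y|>1,\end{cases}\qquad\text{where } u=\frac{|y-x_0|}{|I|}.
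\ee
Then, for $|x|<1$,
\be\label{eq:qbound}
q(x)\le C\Lambda'\exp\Big(\frac1\eta\int_{-1}^1\gamma(\sigma(x)-\sigma(y))\,\lambda(y)\,dy\Big).
\ee
\end{lem}

\begin{proof}
All constants in this proof are independent of $\eta$, provided that $\eta$ is small.

\step{Step 1 (The multiplier).} Divide $(-1,1)$ into consecutive compact intervals $I_j$, $j\in\mathbb Z$, with $\int_{I_j}\lambda=\eta$. Write $\sigma(I_j)=[\sigma_j-\delta_j,\sigma_j+\delta_j]$. Since $\lambda\ge\kappa^{-2}$, we have $2\delta_j\le\eta$. As $q(\pm1)\le2$, the set $\mathcal S$ of indices $j$ with $\max_{I_j}q\ge3$ is finite. Define
\[
B(x)=\prod_{j\in\mathcal S}\frac{(\sigma(x)-\sigma_j)^2+\delta_j^2}{(\sigma(x)-\sigma_j)^2+\pi^2}.
\]
This function is holomorphic in $\Omega$, positive on $(-1,1)$, and tends to $1$ at $\pm1$. It vanishes at $z_j=\tanh(\sigma_j+i\delta_j)\in\C_+$ for $j\in\mathcal S$. Also $|B|\le1$, because $|\zeta\mp i\delta_j|\le|\zeta\mp i\pi|$ for $\zeta$ in the strip.

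For $|x|<1$ and $y\in I_j$ we have $(\sigma(x)-\sigma(y))^2\le2(\sigma(x)-\sigma_j)^2+2\delta_j^2$. So the logarithm of the $j$-th factor is at least $-\gamma(\sigma(x)-\sigma(y))$. We average over $y\in I_j$ with weight $\lambda/\eta$ and sum over $j$. This shows that $1/B(x)$ is at most the exponential in \eqref{eq:qbound}. It therefore suffices to prove
\[
M:=\max_{[-1,1]}Bq\le C\Lambda' .
\]

\step{Step 2 (Cauchy's formula at the maximum).} We may assume $M>3$. Then the maximum is attained at some $x_0\in I_j$ with $j\in\mathcal S$. Let $\ell=|I_j|$ and $r=1-|x_0|\asymp\kappa(x_0)^2$. On the disc $|\sigma-\sigma_j|\le\eta$, the derivative of $\tanh$ equals $\kappa(x_0)^2(1+O(\eta))$. Consequently
\[
\ell\le Cr,\qquad \Im z_j\asymp|x_0-z_j|\asymp\ell,\qquad |y-z_j|\asymp\ell(1+u)\quad\text{for }y\in\R .
\]
Take $P$ as in the hypothesis, with $I=I_j$, and consider
\[
F(y)=\langle P(y)f(y),h(y)\rangle\,B(y)\,\frac{|x_0-z_j|^2}{(y-z_j)(y-\overline z_j)}.
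\]
By Lemma \ref{lem:WH}, the first factor is a rational function of $y$ without poles in $\overline\C_+$, and it is $O(|y|)$. Since $B(z_j)=0$, the function $F$ is bounded and holomorphic in $\C_+$, and it is $O(1/|y|)$ at infinity. Moreover, $F(x_0)=M$ because $E(x_0)=0$. Cauchy's formula gives
\[
M=\frac1\pi\int_\R\frac{\Im F(y)}{y-x_0}\,dy .
\]
Now $\langle Pf,h\rangle=q-\langle Ef,h\rangle$. On $(-1,1)$, the term $q$ does not contribute to $\Im F$, and $B|f||h|\le M/\kappa$ by \eqref{eq:q}. Using \eqref{eq:q} also for $|y|>1$, we obtain $M\le CM\mathcal I_1+C\mathcal I_2$, where
\[
\mathcal I_1=\int_{|y|<1}\frac{|E(y)|\,dy}{\kappa(y)|y-x_0|(1+u)^2},\qquad
\mathcal I_2=\int_{|y|>1}\Big(|y|+\frac{y^2|E(y)|}{\kappa(y)}\Big)\frac{dy}{|y-x_0|(1+u)^2}.
\]

\step{Step 3 (The two integrals).} Let $p(u)=u^{-2/3}(1+u)^{-5/6}$. Then $p\in L^1(0,\infty)$ and $p(u)\le1/u$. By \eqref{eq:E},
\[
\mathcal I_1\le C\eta\,\frac{r^{1/2}}\ell\int_{-1}^1\frac{p(u)}{\kappa(y)}\,dy .
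\]
On the set $1-|y|\ge r/2$ we use $\kappa\ge cr^{1/2}$ and $\int p(u)\,dy\le C\ell$. On the remaining set we have $p(u)\le2\ell/r$ and $\int dy/\kappa\le Cr^{1/2}$. Hence $\mathcal I_1\le C\eta$.

In $\mathcal I_2$ we write $|y|=1+v$. Then $|y-x_0|\ge r+v$ and $(1+u)^{-1}\le Cr/(r+v)$. Also $|y|\le(r+v)/r$ and $\kappa^2\ge v|y|$. Therefore
\[
\mathcal I_2\le C\int_0^\infty\Big(\frac r{(r+v)^2}+\frac{\Lambda'r^{1/2}}{v^{1/2}(r+v)}\Big)dv\le C\Lambda' .
\]
Thus $M\le C\eta M+C\Lambda'$, and we conclude by fixing $\eta$ small.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:density}}
(i) Let $\mu=(\mathcal M(1_{[-1,1]}|U'|^{3/2}))^{2/3}$, where $\mathcal M$ is the uncentered Hardy--Littlewood maximal operator. As $\mathcal M$ is bounded on $L^{4/3}$, we have $\|\mu\|\le C\Lambda$. We apply Lemma \ref{lem:max} with
\[
\lambda=\frac\mu\kappa+\frac1{\kappa^2},\qquad P\equiv U(x_0),\qquad \Lambda'=C(1+\Lambda).
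\]
The second bound in \eqref{eq:E} follows from the Cauchy--Schwarz inequality and the boundedness of $U$. For the first, note that $\kappa\le2\kappa(x_0)$ on $I$, because $|\sigma(I)|\le\eta$. Thus $|I|\inf_I\mu\le2\eta\kappa(x_0)$. The convex hull of $I\cup\{y\}$ has length at most $|I|(1+u)$. So H\"older's inequality gives, for $|y|<1$,
\be\label{eq:holder}
|U(y)-U(x_0)|\le|I|\,u^{1/3}(1+u)^{2/3}\inf_I\mu\le2\eta\,\kappa(x_0)\,u^{1/3}(1+u)^{2/3}.
\ee
Since $d\sigma=dy/\kappa^2$, the integral in \eqref{eq:qbound} is at most $\|\gamma\|_{L^2}\|\mu\|+\|\gamma\|_{L^1}\le C(1+\Lambda)$. Now \eqref{eq:g} proves (i).

\medskip
(ii) Let $t\ge1$ and $z\in\R$. The rescaled datum is $U(x)=U_0(z+tx)$. Put $Z_t(x)=Z(z+tx)$ and $\Delta(x)=t^{-1}+|x+z/t|$. Then
\[
\|U'-Z_t'\|\le\eps t^{1/2},\qquad\Lambda\le C_Zt^{1/2},\qquad|Z_t^{(n)}|\le C_Z\Delta^{-n}\quad\text{for }n=0,1,2 .
\]
Define $\mu$ as above, with $U'-Z_t'$ in place of $U'$. With $\Delta_0=\Delta(x_0)$ and $N\ge1$ to be chosen, we take
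\[
\lambda=\frac\mu\kappa+N\Big(\frac1{\kappa^2}+\frac1\Delta\Big),\qquad P(y)=U(x_0)+Z_t'(x_0)\,\frac{i\Delta_0(y-x_0)}{y-x_0+i\Delta_0}.
\]
Write $E=E_1+E_2$ with $E_1(y)=(U-Z_t)(y)-(U-Z_t)(x_0)$. Then $E_1$ obeys the bound in \eqref{eq:holder}. By Taylor's formula,
\[
|E_2(y)|\le C_Z\min\{1,|y-x_0|^2/\Delta_0^2\}.
\]
As $\Delta_0\ge1/t$, the second bound in \eqref{eq:E} holds with $\Lambda'=C_Zt^{1/2}$. From $\int_I\lambda=\eta$ we get $|I|\le CN^{-1}\min\{\kappa(x_0)^2,\Delta_0\}$. Hence
\[
|E_2(y)|\le C_Z(|I|/\Delta_0)^{3/2}u^{3/2}\le C_ZN^{-3/2}t^{1/2}\kappa(x_0)\,u^{3/2}.
\]
So the first bound in \eqref{eq:E} holds for $N=C_Z't^{1/3}$ with $C_Z'$ large. Since $dy\le d\sigma$, the integral in \eqref{eq:qbound} is at most
\[
C\eps t^{1/2}+N\big(\|\gamma\|_{L^1}+\|\gamma\|_{L^{15}}\|\Delta^{-1}\|_{L^{15/14}}\big)\le C\eps t^{1/2}+CNt^{1/15}.
\]
As $\frac13+\frac1{15}=\frac25$, part (ii) follows from \eqref{eq:g}.\hfill$\qed$

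\section{A Priori Bounds for Sobolev Norms}\label{sec:sobolev}

A \emph{weight} is a continuous nondecreasing function $m$ on $[0,\infty)$ with $m(0)=0$ and $m(2\xi)\le Km(\xi)$ for some $K$. In this section, constants may also depend on $K$. We set
\[
\|U\|_m^2=\int_\R|\xi|\,m(|\xi|)\,|\widehat V(\xi)|^2d\xi .
\]
The weight $m(\xi)=\xi^{2s-1}$ gives the $\dot H^s$-norm, up to a constant factor.

\begin{thm}[Tame Estimate]\label{thm:tame}
Let $U(t)$ be a rational solution and put
\[
\Ms=2+|t|\max_{\tau\in\{0,t,-t\}}\|e_{U(\tau)}\|_\infty .
\]
Then $\|U(t)\|_m\le\Ms^C\|U_0\|_m$. In particular,
\be\label{eq:tame}
\|U(t)\|_m\le C\exp(C\Lambda_t(U_0))\,\|U_0\|_m .
\ee
\end{thm}

The last claim follows from the first by \eqref{eq:hardy} and Theorem \ref{thm:density}\,(i). Rescaling a weight does not change $K$, so we assume $t=1$ in the rest of this section.

\subsection*{Reduction to the Light Cone}
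Let $\EE=\C^d\oplus L^2_-$ be the Hilbert space of functions $c+h$ with norm $(|c|^2+\|h\|^2)^{1/2}$. Let $T^-=\Pi_-U_0$, acting on $L^2_-$. For real $z$ we define $A_\pm:\Hfr\to\Hfr$, $L_\pm:\Hfr\to\EE$ and $\Gamma:\EE\to\Hfr$ by
\[
A_\pm=X^*-z\pm T,\qquad L_\pm=J\pm H,\qquad \Gamma(c+h)=V_+c+H^*h .
\]
Thus $(x-z\pm U_0)f=A_\pm f+L_\pm f$ for $f\in\Hfr$, and $U_0\chi-\Gamma\chi\in\EE$ for $\chi\in\EE$.

By \eqref{eq:lax}, we have $A_\pm^{-1}=\UU(\pm1)^*R(z)\,\UU(\pm1)$. Hence \eqref{eq:S} and Lemma \ref{lem:hankel}, applied to $U(\pm1)$, give
\be\label{eq:resolvent}
\|A_\pm^{-1}V_+\|\le\Ms,\qquad\|L_\pm A_\pm^{-1}H^*\|\le C\Ms,
\ee
as well as
\be\label{eq:recover}
JR(z)H_{U(1)}^*=JA_+^{-1}H^*S(1).
\ee

Proposition \ref{prop:GL}\,(i) shows that $A_-A_+=(X^*-z)^2-1+\Gamma L_+$. Let
\[
\mathcal R=((X^*-z)^2-1)^{-1}=\tfrac12\big(R(z+1)-R(z-1)\big),\qquad F(z)=1+L_+\mathcal R\,\Gamma .
\]
By direct multiplication, $F(z)$ is invertible on $\EE$, and
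\be\label{eq:Finv}
F(z)^{-1}=1-L_+A_+^{-1}A_-^{-1}\Gamma,\qquad F(z)L_+A_+^{-1}=L_+\mathcal RA_- .
\ee
We have $\mathcal RA_-=\frac12\sum_\pm R(z\pm1)(1\mp T)$. Also, $U_0^2=1$ implies $TH^*=-H^*T^-$. Therefore
\be\label{eq:FG}
\boxed{L_+A_+^{-1}H^*=F(z)^{-1}G(z)}\quad\text{with}\quad G(z)=\frac12\sum_\pm L_+R(z\pm1)H^*(1\pm T^-).
\ee
By \eqref{eq:recover}, the left side encodes $U(1)$, whereas $F$ and $G$ are explicit in terms of $U_0$.

\begin{lem}\label{lem:inverse}
We have $\|F(z)^{-1}\|\le C\Ms^2$ for all $z\in\R$.
\end{lem}

\begin{proof}
By translation, assume $z=0$. Let $\chi\in\EE$ have norm one and put $g=A_-^{-1}\Gamma\chi$. By \eqref{eq:Finv}, we must bound $L_+A_+^{-1}g$. Define
\[
\vartheta=(x-U_0)g-U_0\chi=L_-g-(U_0\chi-\Gamma\chi)\in\EE .
\]
Then $\|\vartheta/(x-i)\|\le C\Ms$. This follows from \eqref{eq:resolvent}, using the first expression when $\chi\in\C^d$ and the second when $\chi\in L^2_-$.

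Let $\psi=g+\chi$ and $\zeta=(x-U_0)\psi=x\chi+\vartheta$. Since $(x^2-1)\psi=(x+U_0)\zeta$, the function $(x^2-1)g/(x+i)^3\in L^2_+$ has norm at most $C\Ms$. Cauchy's formula gives $|g(i)|+|g'(i)|\le C\Ms$.

Now we apply the identity $(x-i)^2=(x+U_0)(x-U_0-i)-i(x-U_0)$ to $\psi$. We get
\[
g+\chi=(x+U_0)\theta-\frac{i\zeta}{(x-i)^2},\qquad\text{where }\theta=\frac{\zeta-i\psi}{(x-i)^2}=\theta_++\theta_-
\]
and
\[
\theta_+=-iR(i)^2g\in\Hfr,\qquad\theta_-=\frac1{x-i}\Big(\chi-ig'(i)+\frac{\vartheta-ig(i)}{x-i}\Big)\in L^2_- .
\]
The functions $\theta_-$, $x\theta_-$ and $\zeta/(x-i)^2$ belong to $\EE$ and have norm at most $C\Ms$. Separating the components in $L^2_+$ and in $\EE$, we find
\[
g=A_+\theta_++H^*\theta_-,\qquad\chi=L_+\theta_++x\theta_-+T^-\theta_--\frac{i\zeta}{(x-i)^2}.
\]
The second equation gives $\|L_+\theta_+\|\le C\Ms$. The first gives $L_+A_+^{-1}g=L_+\theta_++L_+A_+^{-1}H^*\theta_-$, and we conclude by \eqref{eq:resolvent}.
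\end{proof}

\subsection*{An Algebra of Operator Functions}
Consider bounded operator functions $F=\alpha+F_0$ on $\R$, where $\alpha\in\C$ and $F_0$ is square integrable with values in the Hilbert--Schmidt operators on $\EE$. Let $\|F\|_\infty$ be the supremum of the operator norm, and put
\[
[F]^2=\int m(|\xi|)\|\widehat F_0(\xi)\|_{HS}^2\,d\xi=\int_0^\infty\mathcal T_\rho(F)^2\,dm(\rho),\qquad \mathcal T_\rho(F)^2=\int_{|\xi|>\rho}\|\widehat F_0\|_{HS}^2\,d\xi .
\]
Fix a Schwartz function $\phi$ with $1_{[-1,1]}\le\widehat\phi\le1_{[-2,2]}$, and write $\phi_\rho(x)=\rho\phi(\rho x)$.

\begin{lem}\label{lem:algebra}
For functions of this type, $[FG]\le C(\|F\|_\infty[G]+[F]\|G\|_\infty)$. If $G$ has no constant part and $\|F\|_\infty,\|F^{-1}\|_\infty\le b$ with $b\ge2$, then
\[
[F^{-1}G]\le b^C\big([G]+[F]\|G\|_\infty\big).
\]
\end{lem}

\begin{proof}
Let $F_\rho=\phi_\rho*F$. The product $F_\rho G_\rho$ has frequencies in $[-4\rho,4\rho]$, and
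\[
FG-F_\rho G_\rho=(F-F_\rho)G+F_\rho(G-G_\rho).
\]
Hence $\mathcal T_{4\rho}(FG)\le C(\mathcal T_\rho(F)\|G\|_\infty+\|F\|_\infty\mathcal T_\rho(G))$. We square, integrate against $dm(\rho)$ and use $m(\xi)\le K^2m(\xi/4)$. This proves the product estimate.

Next, $P=1-b^{-2}F^*F$ satisfies $0\le P\le\theta:=1-b^{-4}$, and $F^{-1}G=b^{-2}\sum_{n\ge0}P^nF^*G$. Write $P^n=P^{\lfloor n/2\rfloor}P^{\lceil n/2\rceil}$. Induction with the product estimate gives
\[
[P^n]\le(2C)^{\lceil\log_2n\rceil}\theta^{n-1}[P]\qquad\text{for }n\ge1 .
\]
The first factor grows only polynomially in $n$. Summing the series proves the second claim.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:tame}}
We define $[\,\cdot\,]$ in the same way for functions of $z$ with values in any Hilbert space. The Fourier transform of $Q_z(x)$ in $(x,z)$ is $2\pi i\,\widehat V(\xi+\xi')1_{\xi,\xi'>0}$. Since $\int_0^\xi m\asymp\xi m(\xi)$, it follows that
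\be\label{eq:Qnorm}
[z\mapsto Q_z]\asymp\|U\|_m\qquad\text{for every rational }U .
\ee
By Lemma \ref{lem:hankel}, the operators $L_+R(z)H^*$ and $HR(z)V_+=HQ_z$ are images of $Q_z$ under fixed linear maps of norm at most $C\Ms^{1/2}$. This accounts for $G$ and for all blocks of $F-1$ except
\[
J\mathcal RV_+=\tfrac12\big(V_+(z-1)-V_+(z+1)\big).
\]
This block has Fourier transform $-i\sin(\xi)\widehat V_+(\xi)$, and $\sin^2\xi\le|\xi|$. So its seminorm is at most $\|U_0\|_m$. It is also bounded by $C\Ms$, as we see by averaging
\[
V_+(z+1)-V_+(z-1)=(x-z+1)Q_{z-1}(x)-(x-z-1)Q_{z+1}(x)
\]
over $|x-z|<1$. Altogether,
\[
\|F\|_\infty+\|G\|_\infty\le C\Ms,\qquad[F]+[G]\le C\Ms\|U_0\|_m,
\]
where $G(z)$ is extended by zero on $\C^d$. Lemmas \ref{lem:inverse} and \ref{lem:algebra} give $[F^{-1}G]\le\Ms^C\|U_0\|_m$. On the other hand, we apply \eqref{eq:Qnorm} and Lemma \ref{lem:hankel} to $U(1)$, and then use \eqref{eq:recover} and \eqref{eq:FG}. This yields
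\[
\|U(1)\|_m\le C\,[z\mapsto JR(z)H_{U(1)}^*]\le C\,[F^{-1}G],
\]
which completes the proof.\hfill$\qed$

\section{Global Well-Posedness on the Line}\label{sec:gwp}

We begin with uniqueness. For $s>\frac12$, multiplication is continuous from $H^s\times H^{s-1}$ to $H^{s-1}$. So \eqref{eq:HWM} makes sense for $U\in C(I;H^s_\bullet)$. It implies that $U_\infty$ is constant and that $V\in C^1(I;H^{s-1})$.

\begin{prop}[Unconditional Uniqueness]\label{prop:unique}
Let $s>\frac12$ and let $I\ni0$ be an interval. Every solution $U\in C(I;H^s_\bullet)$ satisfies \eqref{eq:explicit}, and is therefore determined by $U(0)$.
\end{prop}

\begin{proof}
We may assume that $s<1$ and that $I$ is compact. Let $(\theta,U)$ range over a large bounded open subset of $\R\times H^s_\bullet$. On $\Pi_+H^s$ and on $\Pi_+H^{s-1}$, the operators $T_U$ are uniformly bounded, and $R(z)=\Pi_+(x-z)^{-1}$ has norm $O(1/\Im z)$ as $\Im z\to\infty$. Fix $z$ with $\Im z$ large. By the Neumann series, the function
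\[
f_{\theta,U}=(X^*+\theta T_U-z)^{-1}V_+=R(z)(1+\theta T_UR(z))^{-1}V_+\in H^s
\]
and the linear map $\ell_{\theta,U}(g)=[(1+\theta T_UR(z))^{-1}g](z)$ on $\Pi_+H^{s-1}$ depend continuously on $(\theta,U)$. Let $\mathcal G(\theta,U)=\ell_{\theta,U}(V_+)=-Jf_{\theta,U}$. The resolvent identity reads
\[
\mathcal G(\tilde\theta,\tilde U)-\mathcal G(\theta,U)=\ell_{\theta,U}\big(\tilde V_+-V_+-(\tilde\theta T_{\tilde U}-\theta T_U)f_{\tilde\theta,\tilde U}\big).
\]
Along any solution we therefore have $\frac d{d\tau}\mathcal G(t-\tau,U(\tau))=\mathcal N(t-\tau,U(\tau))$, where
\[
\mathcal N(\theta,U)=\ell_{\theta,U}\big(\Pi_+\dot U+T_Uf_{\theta,U}-\theta\,\Pi_+(\dot Uf_{\theta,U})\big),\qquad\dot U:=-\tfrac i2[U,|D|U].
\]
The function $\mathcal N$ is continuous. It vanishes for rational $U$, because along a rational solution $\mathcal G(t-\tau,U(\tau))=V_+(t,z)$ does not depend on $\tau$. By Lemma \ref{lem:dense}, $\mathcal N$ vanishes identically. Thus every solution satisfies $V_+(t,z)=\mathcal G(0,U(t))=\mathcal G(t,U(0))$. This is \eqref{eq:explicit} for large $\Im z$, and by analyticity for all $z\in\C_+$.
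\end{proof}

\begin{lem}\label{lem:low}
For two rational solutions and $\rho>0$,
\[
\|1_{[0,\rho]}(D)(V_+(t)-\tilde V_+(t))\|\le\|V_+(0)-\tilde V_+(0)\|+\rho|t|\,\|U_0-\tilde U_0\|_{L^\infty}\|\tilde V_+(0)\| .
\]
\end{lem}

\begin{proof}
By \eqref{eq:lax}, we have $\widehat{\UU f}(\xi)=I_+e^{-i\xi(X^*+tT)}f$ for $f\in\dom X^*$ and $\xi>0$. By Duhamel's formula, the Fourier transform of $V_+(t)-\tilde V_+(t)-\UU(V_+(0)-\tilde V_+(0))$ at $\xi$ is
\[
-it\int_0^\xi\widehat{\UU k_\tau}(\xi-\tau)\,d\tau,\qquad k_\tau=(T-\tilde T)\,e^{-i\tau(X^*+t\tilde T)}\tilde V_+(0).
\]
The semigroup is contractive and $\UU$ is unitary, so Minkowski's inequality gives the claim.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:gwp}}
Let $U_{0,n}$ be any sequence of rational maps converging to $U_0$ in $H^s_\bullet$. Such sequences exist by Lemma \ref{lem:dense}. Since $s\ge1$, the numbers $\Lambda_t(U_{0,n})$ are bounded for $|t|\le t_0$.

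The high frequency tails of the $U_{0,n}$ are uniformly small in $H^s$. So there is a continuous nondecreasing function $w\ge1$, with $w(\xi)\to\infty$ and $w(2\xi)\le2w(\xi)$, such that $\sup_n\|U_{0,n}\|_m<\infty$ for $m=\xi^{2s-1}w$. By \eqref{eq:tame},
\[
\sup_n\sup_{|t|\le t_0}\int_{|\xi|>\rho}|\xi|^{2s}|\widehat V_n(t,\xi)|^2d\xi\to0\qquad\text{as }\rho\to\infty .
\]
Together with Lemma \ref{lem:low}, this shows that $(U_n)$ is a Cauchy sequence in $C([-t_0,t_0];H^s_\bullet)$. As the approximating sequence was arbitrary, the rational flow extends to a continuous map $H^s_\bullet\to C([-t_0,t_0];H^s_\bullet)$ for every $t_0$. The equation, the conservation of $\|V(t)\|$, and the estimate \eqref{eq:tame} with $m=\xi^{2s-1}$ pass to the limit. This gives existence and \eqref{eq:main}. Uniqueness is Proposition \ref{prop:unique}.

Finally, let $0<\eps<1$ and choose $Z\in C_c^\infty$ with $\|U_0'-Z'\|<\eps$. The same inequality holds for $U_{0,n}$ when $n$ is large. Theorem \ref{thm:density}\,(ii), \eqref{eq:hardy} and Theorem \ref{thm:tame} give, in the limit,
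\[
\|U(t)\|_{\dot H^s}\le\exp\big(C_s\eps|t|^{1/2}+C_{s,Z}|t|^{2/5}\big)\|U_0\|_{\dot H^s}\qquad\text{for }|t|\ge1 .
\]
Since $\eps$ is arbitrary, \eqref{eq:littleo} follows.\hfill$\qed$

\section{Non-Decaying and Periodic Data}\label{sec:torus}

On $C^2_b(\R)$ we define $|D|U(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{U(x)-U(y)}{(x-y)^2}\,dy$. For periodic functions this agrees with the operator $|D|$ on $\T$.

\subsection*{Proof of Theorem \ref{thm:torus}\,(i)}
\textbf{Step 1 (Uniform bounds).} We claim that solutions in $H^\infty_\bullet$ satisfy
\be\label{eq:Cb}
\sup_{|t|\le t_0}\|U(t)\|_{C_b^n}\le C(n,t_0,\|U_0\|_{C_b^{n+2}}).
\ee
By Theorem \ref{thm:gwp} and Lemma \ref{lem:dense}, it suffices to treat rational solutions. For rational $U$ we have
\[
\|\pt_z^nQ_z\|\le C_n\|U\|_{C_b^{n+1}}\quad(n\ge0),\qquad|\pt^nV_+(z)|\le\|\pt_z^nQ_z\|+n\|\pt_z^{n-1}Q_z\|\quad(n\ge1).
\]
The first bound holds because $|\pt_z^n\frac{U(x)-U(z)}{x-z}|\le C_n\|U\|_{C_b^{n+1}}(1+|x-z|)^{-1}$. For the second, differentiate $(x-z)Q_z(x)=V_+(x)-V_+(z)$ in $z$ and average over $x\in(z,z+1)$.

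By the description of $F$ and $G$ in the proof of Theorem \ref{thm:tame}, their $C_b^n$-norms are thus bounded in terms of $\|U_0\|_{C_b^{n+1}}$. The same holds for $F^{-1}G$, by Lemma \ref{lem:inverse} and Theorem \ref{thm:density}\,(i). Now \eqref{eq:recover}, \eqref{eq:FG}, Lemma \ref{lem:hankel} and the second bound above control $\|U(1)\|_{C^n_b}$. By the symmetries we obtain such a bound for $1\le|t|\le t_0+3$. For $|t|\le1$ we write $t=(t+2)-2$ and apply it twice. This proves \eqref{eq:Cb}.

\step{Step 2 (Existence).} Fix $U_\infty\in\Gr$. Choose maps $U_{0,n}$, bounded in $C_b^\infty(\R;\Gr)$, which equal $U_0$ for $|x|\le2\pi n$ and $U_\infty$ for $|x|\ge2\pi n+2$. To construct them, slow the parametrization of $U_0$ down to rest and then follow a geodesic to $U_\infty$. By \eqref{eq:Cb}, the equation and the Arzel\`a--Ascoli theorem, a subsequence of the solutions $U_n$ converges in $C^\infty_{\mathrm{loc}}(\R\times\R)$. By dominated convergence, the limit is a solution in the stated class.

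\step{Step 3 (Uniqueness).} For two solutions in this class, let $W=(U-\tilde U)/(x+i)$. With the Hilbert transform $\mathsf H$, the integral formula for $|D|$ gives
\[
\pt_tW=-\tfrac i2\big[U,|D|W+(x+i)^{-1}\mathsf HW\big]-\tfrac i2\big[W,|D|\tilde U\big].
\]
The operator $[U,\cdot\,]$ is self-adjoint on $L^2$, and its commutator with $|D|$ is bounded by Calder\'on's theorem \cite{Ca-65}. Hence $|\frac d{dt}\|W\|^2|\le C\|W\|^2$, and uniqueness follows.\hfill$\qed$

\subsection*{Proof of Theorem \ref{thm:torus}\,(ii)}
First let $U_0$ be smooth and periodic. Then $U(t)$ is periodic by uniqueness. For a weight $m$, put $\|U\|_{m,\T}^2=\sum_{j}|j|\,m(|j|)|\widehat U(j)|^2$. We transfer \eqref{eq:tame} to $\T$ by means of the solutions $U_n$ from Step 2. Their data satisfy
\[
\Lambda_t(U_{0,n})\le C(1+|t|)\|U_0\|_{H^1(\T)} .
\]

Consider the measures $n^{-1}|\widehat V_{0,n}(\xi)|^2d\xi$. Each of their moments is bounded in $n$. Their Fourier transforms are normalized autocorrelations of $V_{0,n}$, and they converge pointwise to a multiple of the autocorrelation of the periodic function $U_0-U_\infty$. By L\'evy's continuity theorem, $n^{-1}\|U_{0,n}\|_m^2\to c\|U_0\|_{m,\T}^2$ with an absolute constant $c$.

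Next, we apply Steps 2 and 3 to arbitrary sequences of translates $U_{0,n}(\cdot+2\pi j_n)$ with integers $|j_n|\le\frac34n$. This shows that $U_n(t)-U(t)\to0$ uniformly on $|x|\le\frac32\pi n$. Let $\psi\in C_c^\infty(\R\setminus\{0\})$ satisfy $|\psi(\xi)|^2\le|\xi|m(|\xi|)$. Since $\psi(D)$ is the convolution with a Schwartz function,
\[
\|\psi(D)U(t)\|_{L^2(\T)}^2=\lim_{n\to\infty}\frac1n\int_{-\pi n}^{\pi n}|\psi(D)U_n(t)|^2dx\le\liminf_{n\to\infty}\frac1n\|U_n(t)\|_m^2 .
\]
Taking the supremum over $\psi$ and using \eqref{eq:tame}, we obtain
\be\label{eq:tameT}
\|U(t)\|_{m,\T}\le\exp\big(C(1+|t|)\|U_0\|_{H^1(\T)}\big)\|U_0\|_{m,\T}.
\ee

For rational data on $\T$, our solutions agree with those of \cite{GeLe-26a} by uniqueness. These data are dense in $H^s(\T;\Gr)$ by Lemma \ref{lem:dense}. We can now repeat the approximation argument for Theorem \ref{thm:gwp}. The high frequencies are controlled by \eqref{eq:tameT}, and the low frequencies by the continuity of $\Phi$ in $H^{1/2}(\T)$.\hfill$\qed$

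\section{Focusing Wave Trains}\label{sec:lower}

In this section, a solution is either $\Phi_t(U_0)$ with $U_0\in H^s_\bullet$, $s>\frac12$, or one of the solutions from Theorems \ref{thm:gwp} and \ref{thm:torus}\,(i). In each case there are rational solutions $U_n$ such that $U_n(0)\to U_0$ locally uniformly, and such that $U_n(t)\to U(t)$ in $H^{1/2}_\bullet$ or locally uniformly. For $0<\alpha<1$, let $[U]_{C^\alpha}\in[0,\infty]$ be the H\"older seminorm on $\R$.

\begin{lem}[Quasimodes]\label{lem:quasi}
Let $t,z\in\R$, and let $f\in\dom X^*$ satisfy $\|f\|=1$ and $\|(X^*+tT_{U_0}-z)f\|<\delta$. Then
\[
\|H_{U_0}f\|\le(2\rho\delta)^{1/2}+C\rho^{-\alpha}[U(t)]_{C^\alpha}\qquad\text{for all }\rho>0 .
\]
\end{lem}

\begin{proof}
Let $g_n=\UU_n(t)f$. By \eqref{eq:lax}, we have $\|g_n\|=1$ and $\|(X^*-z)g_n\|<\delta$ for large $n$. Moreover,
\[
\|H_{U_n(t)}g_n\|=\|H_{U_n(0)}f\|\to\|H_{U_0}f\| .
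\]
The inequality $\|v\|_\infty^2\le2\|v\|\|v'\|$ on $(0,\infty)$, applied to $v=e^{iz\xi}\widehat g_n$, gives $|\widehat g_n|^2\le4\pi\delta$. So the part of $g_n$ with frequencies in $[0,\rho]$ has norm at most $(2\rho\delta)^{1/2}$. The remaining part is annihilated by the Hankel operator with symbol $\phi_{\rho/2}*U(t)$. This symbol differs from $U(t)$ by at most $C\rho^{-\alpha}[U(t)]_{C^\alpha}$ in $L^\infty$. Hence $\|H_{U(t)}g_n\|$ obeys the asserted bound.

It remains to see that $(H_{U_n(t)}-H_{U(t)})g_n\to0$. If $U_n(t)\to U(t)$ in $H^{1/2}_\bullet$, the Hankel operators converge in Hilbert--Schmidt norm. If the convergence is locally uniform, we use that $g_n=(X^*g_n+Jg_n)/x$ has uniformly small $L^2$-tails at infinity.
\end{proof}

Given $U_\infty\in\Gr$, choose an orthonormal basis $\mathbf e_1,\dots,\mathbf e_d$ in which $U_\infty=\operatorname{diag}(1,-1)\oplus U_\flat$. Fix $p\in C_c^\infty((-2,2);[0,3])$ with $p(y)=\sqrt{3-y}$ on $[-1,1]$. Let $t>0$, $0<a\le\frac13$, $N\ge1$ and $x_*\in\R$, and put $\ell=a^2t$ and $y=(x-x_*)/\ell$. The \emph{wave train} with these parameters is the smooth map $W:\R\to\Gr$ given by
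\[
W=\begin{pmatrix}u&\overline w\\w&-u\end{pmatrix}\oplus U_\flat,\qquad u=1-a^2p(y)^2,\qquad w=a\,b(y)e^{2iNy},
\]
where $b=p\sqrt{2-a^2p^2}$. It equals $U_\infty$ for $|y|\ge2$, and
\be\label{eq:train}
\|W-U_\infty\|_{H^s}\le C_s\,a\,\ell^{1/2}(1+N/\ell)^s\qquad\text{for }s\ge0 .
\ee

\begin{prop}[Focusing]\label{prop:focus}
There is an absolute constant $N_0$ with the following property. Let $N\ge N_0$ and $e^{-N/100}\le a\le\frac13$, and suppose that $U_0=W$ on $|x-x_*|\le\ell$. Then
\[
[U(t)]_{C^\alpha}\ge c\,a\,\big(e^{N/10}/t\big)^\alpha .
\]
\end{prop}

Note that nothing is assumed about the values of $U_0$ outside this interval.

\begin{proof}
Let $\varphi(x)=\ell^{-1/2}e^{iNy-Ny^2}$, so that $\|\varphi\|=(\pi/2N)^{1/4}$. We claim that
\be\label{eq:errors}
\|1_{|y|>1}\,y\varphi\|+\|\Pi_-\varphi\|+\|\Pi_+(1_{|y|\le1}\overline w\varphi)\|\le Ce^{-N/4}.
\ee
The first two terms are Gaussian tails. For the third, note that $b|_{[-1,1]}$ extends holomorphically to $|y|\le2$, with modulus at most $4$. In the integral
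\[
\int_{-1}^1b(y)\,e^{-iNy-Ny^2-iy\xi}\,dy,\qquad\xi\ge0,
\]
we replace $[-1,1]$ by the other three sides of the rectangle $[-1,1]-i[0,\frac12]$. This gives the bound $Ce^{-N/4}/(1+\xi)$, and \eqref{eq:errors} follows.

Let $z=x_*+3\ell-t$ and $f_0=(\Pi_+\varphi)\mathbf e_2$. Then $f_0\in\dom X^*$ and
\[
(X^*+tT_{U_0}-z)f_0=\Pi_+\big((x-z+tU_0)\varphi\,\mathbf e_2\big)-t\,\Pi_+\big(U_0(\Pi_-\varphi)\mathbf e_2\big).
\]
For $|y|\le1$ we have $tu=x-z$, and thus $(x-z+tU_0)\mathbf e_2=t\overline w\,\mathbf e_1$. For $|y|>1$ we have $|(x-z+tU_0)\mathbf e_2|\le Ct|y|$. By \eqref{eq:errors}, the left side has norm at most $Cte^{-N/4}$.

Similarly, the first component of $H_{U_0}f_0$ differs from $1_{|y|\le1}\overline w\varphi$ by $O(e^{-N/4})$ in $L^2$, and $|w|\ge a$ for $|y|\le1$. For large $N$, the function $f=f_0/\|f_0\|$ therefore satisfies
\[
\|(X^*+tT_{U_0}-z)f\|<\delta:=te^{-N/5},\qquad\|H_{U_0}f\|\ge a/2 .
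\]
We conclude by Lemma \ref{lem:quasi} with $\rho=e^{N/10}/t$, for which $(2\rho\delta)^{1/2}\le a/4$.
\end{proof}

In the following proofs we use the embedding $H^r\subset C^\alpha$ for $r>\frac12$ and $\alpha=\min\{r-\frac12,\frac12\}$. On the line we also use the conservation of $\|V(t)\|$ to pass from $H^r$ to $\dot H^r$.

\subsection*{Proof of Theorem \ref{thm:ill}}
Fix $t>0$, take $a=e^{-\sqrt N}$, and let $N\to\infty$. The right side of \eqref{eq:train} is $O(a^{2-2s}N^s)$, which tends to zero for every $s<1$. The lower bound in Proposition \ref{prop:focus} tends to infinity for every $\alpha$. This proves (i).

For (ii), let $(t_j)_{j\ge1}$ run through the positive rational numbers, taking each value infinitely often. Choose wave trains $W_j$ with times $t_j$ and amplitudes $a_j=e^{-\sqrt{N_j}}$, such that the functions $W_j-U_\infty$ have disjoint supports. We let $N_j\to\infty$ so fast that $\|W_j-U_\infty\|_{H^{1-1/j}}\le2^{-j}$. Then
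\be\label{eq:sum}
U_0=U_\infty+\sum_j(W_j-U_\infty)
\ee
belongs to $H^s_\bullet$ for all $s<1$. By Proposition \ref{prop:focus}, we have $[\Phi_t(U_0)]_{C^\alpha}=\infty$ for all $\alpha$ and all rational $t>0$. A solution in $C([0,t_0];H^r_\bullet)$ with $r>\frac12$ would satisfy \eqref{eq:explicit} by Proposition \ref{prop:unique}. It would thus coincide with $\Phi_t(U_0)$, which is impossible.\hfill$\qed$

\subsection*{Proof of Theorem \ref{thm:turb}}
For $n\ge2$, let $\mathcal O_n$ be the set of $U_0\in H^\infty_\bullet$ such that
\[
\log\|V(t)\|_{H^{1/2+1/n}}>n\,\omega(t)\qquad\text{for some }t>n .
\]
This set is open by Theorem \ref{thm:gwp}. To see that it is dense, it suffices by Lemma \ref{lem:dense} to approximate a smooth map which equals $U_\infty$ outside a compact set. Outside this set we insert a wave train with a large time $t$ and
\[
N=\ell=\big(\omega(t)\,t^{1/2}\big)^{1/2},\qquad a=(N/t)^{1/2}.
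\]
Then $N\ge t^{1/4}$, and we have $N/\omega(t)\to\infty$ and $Nt^{-1/2}\to0$ as $t\to\infty$. By \eqref{eq:train}, the perturbation is $O(Nt^{-1/2})$ in every $H^s$. Proposition \ref{prop:focus} gives $\log[U(t)]_{C^{1/n}}\ge N/(20n)$ for large $t$. So the perturbed datum lies in $\mathcal O_n$ for large $t$. By Baire's theorem, $\bigcap_n\mathcal O_n$ is a dense $G_\delta$ set, and it has the required property.

For the last claim, take $U_0=W$ with $t=1$ and $a=\frac13$, and let $N\to\infty$. Then $\|U_0'\|\asymp N$ and $\|U_0\|_{\dot H^s}\le CN^s$, while $\|U(1)\|_{\dot H^s}\ge ce^{N/20}$.\hfill$\qed$

\subsection*{Proof of Theorem \ref{thm:torus}\,(iii)}
For the wave trains in the proof of Theorem \ref{thm:ill}\,(i) we have $\ell\to0$. We extend them periodically and apply Proposition \ref{prop:focus}. This proves the first claim.

For the second, take $\ell_j=2^{-j}$, $a_j=(\ell_j/t_j)^{1/2}$ and $N_j=(\log t_j)^2$ for $j\ge1$. We choose $t_j\ge2^j$ so large that Proposition \ref{prop:focus} applies and $\|W_j-U_\infty\|_{H^j}\le2^{-j}$. These trains fit disjointly into one period, and the periodic extension of \eqref{eq:sum} is smooth. Its solution satisfies $[U(t_j)]_{C^\alpha}\ge c\,t_j^{-2}\exp(\alpha(\log t_j)^2/10)$.\hfill$\qed$

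\appendix

\section{Density of Rational Maps}

The following lemma adapts the argument of \cite[Appendix A]{GeLe-24}.

\begin{lem}\label{lem:dense}
Let $\frac12<s\le\infty$. The smooth maps with $U-U_\infty$ compactly supported are dense in $H^s_\bullet$, and so are the rational maps. The maps which are rational in $e^{ix}$ are dense in $H^s(\T;\Gr)$.
\end{lem}

\begin{proof}
Approximate $V$ in $H^s$ by Hermitian $V_n\in C_c^\infty$. The matrix sign function is a smooth retraction onto $\Gr$ from a neighborhood of $\Gr$ in the Hermitian matrices. Since $s>\frac12$, we have $\operatorname{sgn}(U_\infty+V_n)\to U$ in $H^s_\bullet$. This proves the first claim.

Now let $U-U_\infty\in C_c^\infty$. Choose a smooth map $G:\R\to\C^{d\times k}$, constant near $+\infty$ and near $-\infty$, whose columns form a basis of the range of $1-U(x)$. As $GL_k(\C)$ is connected, we can arrange that the two constants are the same matrix $G_\infty$. The span of the functions $(x-\zeta)^{-1}$, $\zeta\notin\R$, is dense in every Sobolev space. So there are rational $G_n$ with $G_n(\infty)=G_\infty$ and $G_n-G\to0$ in all Sobolev norms. For large $n$, the maps
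\[
U_n=1-2G_n(G_n^*G_n)^{-1}G_n^*
\]
are rational with values in $\Gr$, and they converge to $U$ in $H^\infty_\bullet$. On $\T$ the proof is the same, with a periodic $G$ and trigonometric polynomials $G_n$.
\end{proof}

\end{document}
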